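\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Non-semisimple Frobenius structures at higher genus:\\ Givental's formula with a sharp remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

{\em The Gromov--Witten classes} of a compact symplectic manifold $X$ are the classes $\Omega_{g,n}(a_1,\dots,a_n)\in H^*(\M_{g,n})$ obtained by pushing forward virtual fundamental cycles with insertions $a_l\in H^*(X)$. Their integrals against powers of the cotangent classes $\psi_l$, together with genus $0$ descendents, give the higher genus potentials of $X$, with or without descendents.

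Givental \cite{G1} expressed these potentials through genus $0$ data and one copy of the Kontsevich--Witten tau-function for each idempotent of the quantum product. He proved the formula for torus actions with isolated fixed points, and conjectured it whenever the product is generically semisimple. Teleman \cite{Te} proved the conjecture. Beyond the semisimple case, the genus $0$ theory is known to split along the factors of the quantum algebra \cite{HYZZ}, and a formula with non-semisimple blocks in all genera was found for toric bundles in \cite{CGT}.

\medskip

In this paper we drop semisimplicity and bound what Givental's formula misses. The formula acquires one extra factor for each local factor of the generic quantum algebra which is not a field. Our main result, Theorem 1(b), says that {\em in genus $g$ these extra factors pair to zero with every tautological cycle of dimension less than $g-1$.} The bound is sharp for every $g\geq 2$.

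Two complete families of higher genus invariants are then given by closed formulas with no semisimplicity assumption (Theorem 2). Integrals with $\lambda_g\lambda_{g-1}$ and even insertions are computed from genus $0$. Integrals with Norbury's class $\Theta$ are computed from genus $0$ and $1$. The bound also gives a converse to Givental's conjecture: higher genus invariants detect one-dimensional factors of the quantum algebra.

The bound requires one hypothesis, which concerns odd classes only. It holds for every $X$ without odd cohomology, for curves, and for complete intersections in projective space. We have not been able to remove it.

\section{Definitions and examples}

\subsection{Field theories and their generic algebras.}

Let $H$ be a finite-dimensional superspace over a field $k$ of characteristic $0$, with an even non-degenerate pairing $(\cdot,\cdot)$ and a vector $\mathbf 1$. By a {\em theory} we mean a cohomological field theory with unit \cite{KM}. This is a family of even $S_n$-equivariant maps $\Omega_{g,n}:H^{\otimes n}\to H^*(\M_{g,n};k)$ which satisfy the splitting axioms at nodes, together with
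\[ \Omega_{g,n+1}(\dots,\mathbf 1)=\pi^*\Omega_{g,n},\qquad \Omega_{0,3}(a,b,\mathbf 1)=(a,b). \]
Here and below $\pi$ is a map forgetting marked points.

The {\em shift} of $\Omega$ by a formal even vector $t$ is the theory
\[ \Omega^t_{g,n}=\sum_{m\ge0}\frac1{m!}\,\pi_*\Omega_{g,n+m}(\dots,t,\dots,t). \]
We regard it as a theory over the algebraic closure $K$ of the fraction field of $k[[t]]$. Each $a\in H^{\ev}\otimes K$ defines a derivation $\p_a$ of $K$, and for constant arguments
\begin{equation}\label{shift}
\p_a\Omega^t_{g,n}=\pi_*\Omega^t_{g,n+1}(\dots,a).
\end{equation}

The {\em generic algebra} $A$ is $H\otimes K$ with the product $(a\bullet b,c)=\Omega^t_{0,3}(a,b,c)$. It is a direct product of local algebras $A_j$, with units $e_j$ and characters $\chi_j:A_j\to K$. We call a factor {\em simple} if it equals $K$, and {\em residual} otherwise. When both kinds appear in a formula, $i$ runs over the simple factors and $j$ over the residual ones. We put $\Delta_i=1/(e_i,e_i)$.

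The hypothesis on odd classes is:
\begin{equation}\tag{$*$}
\text{in each residual factor, even nilpotent elements annihilate the odd part.}
\end{equation}

{\em Example 1.} The GW-classes of $X$ form a theory over the Novikov field. It is {\em homogeneous} with respect to the Euler field. Condition $(*)$ is empty if $H^{\odd}(X)=0$, and it is evident for curves. For a complete intersection of odd dimension, monodromy fixes $H^{\ev}$ and acts absolutely irreducibly on $H^{\odd}$. Even classes therefore act on $H^{\odd}$ by scalars, and $(*)$ holds.

\medskip

{\em Example 2.} The equivariant GW-classes of a Hamiltonian torus action form a theory over the field generated by the Novikov and equivariant parameters. If the fixed points are isolated, there are no residual factors. This is the case treated in \cite{G1}.

\subsection{The formula.}

An even series $R(z)=1+R_1z+\cdots$ of operators on $H\otimes K$ is {\em unitary} if $R^*(-z)R(z)=1$. It defines a bivector and a vector
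\[ V(z,w)=\sum V_{kl}z^kw^l=\frac{1-R^{-1}(z)R^{-1}(w)^*}{z+w},\qquad T(z)=z\,(\mathbf 1-R^{-1}(z)\mathbf 1). \]
Unitary series act on theories \cite{Te,PPZ}. The theory $R.\Omega$ is a sum over stable graphs, with $R^{-1}(\psi)$ on the legs, $V(\psi',\psi'')$ on the edges, and
\[ \sum_m\frac1{m!}\,\pi_*\Omega(\dots,T(\psi),\dots,T(\psi)) \]
at the vertices.

For $Q(z)=\sum Q_kz^k$, the {\em ancestor potential} of $\Omega^t$ is
\begin{equation}\label{anc}
\A(Q)=\exp\sum_{g,n}\frac{\hbar^{g-1}}{n!}\int_{\M_{g,n}}\Omega^t_{g,n}(Q(\psi_1),\dots,Q(\psi_n)).
\end{equation}
Its value at $Q=0$ is $\exp\sum_{g\geq2}\hbar^{g-1}F^g(t)$. The descendent potential is obtained from $\A$ by the transformation of \cite[Theorem 5.1]{G2}.

Let $\omega^i$ be the theory on a simple factor given by $\omega^i_{g,n}(e_i,\dots,e_i)=\Delta_i^{g-1}$. Its potential is the Kontsevich--Witten function $\tau(\hbar\Delta_i;Q^i)$. Suppose that
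\begin{equation}\label{split}
\Omega^t=R.\Big(\bigoplus_i\omega^i\oplus\bigoplus_j\Omega^j\Big)
\end{equation}
for theories $\Omega^j$ on the residual factors, with potentials $\A^j$. Then
\begin{equation}\label{formula}
\A(Q)=\Big[\,e^{\frac\hbar2\sum V_{kl}(\p_{Q_k},\p_{Q_l})}\prod_i\tau(\hbar\Delta_i;Q^i)\prod_j\A^j(Q^j)\Big]_{Q\mapsto R^{-1}Q+T}.
\end{equation}
Without the last product, this is Givental's formula.

\subsection{The remainder.}

A tautological class $\alpha\in H^{2k}(\M_{g,n})$ has {\em dimension} $\dim\alpha=3g-3+n-k$.

\medskip

{\bf Theorem 1.} {\em Let $\Omega$ be a theory.

(a) There are a unitary $R$ and theories $\Omega^j$ satisfying (\ref{split}), and hence (\ref{formula}). For each simple factor, the series $S^i=\Delta_i^{1/2}R(z)e_i\,e^{u_i/z}$, where $du_i=\chi_i$, solves
\[ z\p_aS^i=a\bullet S^i. \]
If $\Omega$ is homogeneous, then $S^i$ is the unique homogeneous solution of this form, and $R$ is determined by genus $0$.

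(b) Assume $(*)$. For every residual factor and every tautological class $\alpha$,
\[ \int_{\M_{g,n}}\alpha\,\Omega^j_{g,n}(a_1,\dots,a_n)=
\begin{cases}0&\text{if }\dim\alpha<g-1,\\
c_j(\alpha)\,\chi_j(a_1)\cdots\chi_j(a_n)&\text{if }\dim\alpha=g-1.\end{cases} \]
The numbers $c_j(\alpha)$ are determined by the genus $0$ and genus $1$ parts of $\Omega$.}

\medskip

In particular, $\log\A^j$ contains only monomials $\hbar^{g-1}Q_{k_1}\cdots Q_{k_n}$ with $\sum(k_l-1)\leq 2g-2$. By contrast, all monomials of $\log\tau$ have $\sum(k_l-1)=3g-3$.

\medskip

{\bf Corollary.} {\em Assume $(*)$. The generic algebra has a simple factor if and only if $\int\alpha\,\Omega_{g,n}\neq0$ for some $g,n$ and some tautological $\alpha$ with $\dim\alpha<g-1$.}

\medskip

{\em Example 3.} Let $X$ be a curve of genus $h\geq2$. Its algebra is local, and our construction gives $R=1$. Constant maps contribute $(-1)^{g-1}(2-2h)\lambda_{g-1}$ to $\Omega_{g,0}$. The class $\alpha=\lambda_g\lambda_{g-2}$ has dimension $g-1$, and $\int\lambda_g\lambda_{g-1}\lambda_{g-2}\ne0$ by \cite{FP1}. So the bound in the theorem and in the corollary is sharp for every $g\geq2$.

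\section{Weights on a local Frobenius structure}

In this section $\Omega$ is a theory whose generic algebra $A$ is local, is different from $K$, and satisfies $(*)$. We construct weights on $A$ which play the role of the grading on the cohomology of a curve. The weights solve a minimization problem in the spirit of Kempf \cite{Ke}. The Hertling--Manin identity then shows that they control all genus $0$ correlators.

\subsection{Choice of weights.}

Let $\m$ be the maximal ideal of $A^{\ev}$. It is non-zero, since otherwise the pairing would vanish on $A^{\odd}$ and $A$ would equal $K$. For an ideal $J\subset A^{\ev}$, the orthogonal complement $J^\perp$ is its annihilator.

A {\em weighting} is a function $w:A^{\ev}\setminus0\to[0,1]$ such that the sets $W^r=\{w\geq r\}\cup\{0\}$ are ideals, and
\begin{enumerate}
\item[(i)] $W^{>0}=\m$;
\item[(ii)] $(W^r)^\perp=W^{>1-r}$;
\item[(iii)] $(xy,z)=0$ whenever $w(x)+w(y)+w(z)>1$.
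\end{enumerate}
Given (ii), condition (iii) says that $W^rW^s\subset W^{r+s}$. Thus $B=\operatorname{gr}A^{\ev}$ is a graded Frobenius algebra, with $B^0$ and $B^1$ one-dimensional.

Call an ideal {\em invariant} if it is preserved by all derivations of the ring $A^{\ev}$, whether $K$-linear or not. The nilradical $\m$ is invariant because the characteristic is $0$. Sums, products and annihilators of invariant ideals are invariant.

\medskip

{\bf Lemma 1.} {\em If $\dim A^{\ev}>2$, there is a weighting such that all $W^r$ are invariant and $B$ is generated in weights $\leq1/2$.}

\medskip

{\em Proof.} We first find some weighting by invariant ideals. Let $I$ be maximal among the invariant ideals with $\m^\perp\subset I\subset I^\perp$, and put $L=I^\perp\subset\m$.

We claim that $\m L\subset I$. If not, take the largest $k\geq1$ with $\m^kL\not\subset I$. Then $(\m^kL,\m^kL)\subset(\m^{2k}L,L)=0$, so $I+\m^kL$ contradicts maximality.

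Put $J_k=\m^k+L$, and let $\varepsilon>0$ be small. Assign the weight $k\varepsilon$ to $J_k\setminus J_{k+1}$, the weight $1/2$ to $L\setminus I$, and the weight $1-k\varepsilon$ to $J_{k+1}^\perp\setminus J_k^\perp$. Conditions (i) and (ii) are clear. For (iii), suppose that the weights of $x,y,z$ add up to more than $1$. At least one of them lies in $L$.
\begin{itemize}
\item If two lie in $L$, then either the third lies in $\m$, or one of the two lies in $I$. In both cases $(xy,z)=0$.
\item If only $z$ lies in $L$, the weights are $k\varepsilon$, $l\varepsilon$, $1-m\varepsilon$ with $k+l>m$. Then $xy\in J_{m+1}$ is orthogonal to $z$.
\end{itemize}

Among all weightings by invariant ideals, we now minimize
\[ \Phi=-\sum_{0<r<1}\dim B^r\cdot\log\big(r(1-r)\big). \]
The minimum is attained. Indeed, a weighting is a chain of ideals together with a list of numbers. Conditions (ii) and (iii) impose linear equations and weak linear inequalities on the numbers, and only finitely many such systems occur. A limit in which consecutive numbers merge inside $(0,1)$ is again a weighting. Finally, $\Phi\to\infty$ when one of these numbers tends to $0$ or $1$.

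Take a minimizer, and let $1/2<r<1$. Consider the invariant ideal
\[ P=W^{>r}+\sum_{0<s<r}W^sW^{r-s}\ \subset\ W^r, \]
and suppose that $P\neq W^r$. Lower the weight of $W^r\setminus P$ to $r-\eta$, and raise the weight of $P^\perp\setminus W^{>1-r}$ to $1-r+\eta$. For small $\eta>0$ this preserves (i), (ii) and invariance, and it decreases $\Phi$.

It also preserves (iii). We need only consider triples with $(xy,z)\neq0$ whose old weights add up to exactly $1$, and in which some argument $z$ has been raised. Then $z\in P^\perp$, so $xy\notin P$. Hence one of $x,y$ has weight $0$, and the other lies in $W^r\setminus P$. The latter has been lowered, so the sum is still $1$.

This contradicts minimality. Thus $B^r$ is spanned by products of elements of smaller weight for $1/2<r<1$. The same holds for $r=1$, since $B^s\neq0$ for some $0<s<1$, and $B^s\times B^{1-s}\to B^1$ is a perfect pairing. \qed

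\medskip

We fix such a weighting. If $\dim A^{\ev}=2$, we take instead the weighting with $W^1=\m$. All odd elements are given the weight $1/2$.

\subsection{Genus $0$.}

Write $\lan a_1,\dots,a_n\ran=\int_{\M_{0,n}}\Omega^t_{0,n}(a_1,\dots,a_n)$, where each $a_l$ is even or odd.

\medskip

{\bf Proposition 1.} {\em If $\sum w(a_l)>n-2$, then $\lan a_1,\dots,a_n\ran=0$.}

\medskip

{\em Proof.} Let $\nabla_a$ act on $H\otimes K$ by differentiating the coefficients. We first show that on $A^{\ev}$
\begin{equation}\label{nabla}
\nabla_aW^r\subset W^{r+w(a)-1},
\end{equation}
where $W^r=A^{\ev}$ for $r\leq0$.

If $\dim A^{\ev}=2$, it suffices to see that $\nabla_a$ preserves the line $\m=\m^\perp$. This follows by differentiating $(x,x)=0$ for $x\in\m$.

Let $\dim A^{\ev}>2$, and suppose that (\ref{nabla}) fails. Let $\delta>0$ be the least number such that $\nabla_aW^r\subset W^{r+w(a)-1-\delta}$ for all $a$ and $r$. The leading part of $\nabla$ is a non-zero $K$-bilinear operation
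\[ \Gamma:B^s\times B^r\to B^{r+s-1-\delta},\qquad (a,x)\mapsto\Gamma_ax. \]
The number $(\Gamma_ax,y)$ can be non-zero only if the three weights add up to $2+\delta$. In that case $w(x)+w(y)>1$, so $(x,y)=0$. Differentiating gives
\begin{equation}\label{skew}
(\Gamma_ax,y)=-(x,\Gamma_ay).
\end{equation}

The leading part of the bracket $[a,x]=\nabla_ax-\nabla_xa$ is $\beta(a,x)=\Gamma_ax-\Gamma_xa$. The product of a Frobenius manifold satisfies the identity \cite{HM}
\[ \operatorname{Lie}_{a\bullet c}(\bullet)=a\bullet\operatorname{Lie}_c(\bullet)+c\bullet\operatorname{Lie}_a(\bullet), \]
which is a formal consequence of the WDVV equations. It says precisely that
\[ x\mapsto[ac,x]-a[c,x]-c[a,x] \]
is a derivation of the ring $A^{\ev}$. This derivation preserves every $W^r$, by invariance. If $w(a)+w(c)\leq1$, its leading part has the negative degree $w(a)+w(c)-1-\delta$, and so vanishes:
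\begin{equation}\label{leib}
\beta(ac,x)=a\,\beta(c,x)+c\,\beta(a,x).
\end{equation}

If $a$ and $x$ have weights $\leq1/2$, then $\beta(a,x)$ has negative weight and is zero. Such elements generate $B$, and non-zero products have weight $\leq1$. So (\ref{leib}) and antisymmetry give $\beta=0$. Thus $(\Gamma_ax,y)$ is symmetric in $a,x$, and by (\ref{skew}) it is antisymmetric in $x,y$. Such a form vanishes. This contradiction proves (\ref{nabla}). The same estimate holds on odd elements, since $\nabla_a$ preserves $A^{\odd}$.

We now use induction on $n$. The case $n=3$ follows from (iii) and $(*)$. If $n\geq4$ and all arguments are odd, their total weight $n/2$ does not exceed $n-2$. So we may assume that $a_n=a$ is even. By (\ref{shift}),
\[ \lan a_1,\dots,a_{n-1},a\ran=\p_a\lan a_1,\dots,a_{n-1}\ran-\sum_l\lan a_1,\dots,\nabla_aa_l,\dots,a_{n-1}\ran. \]
By (\ref{nabla}), every correlator on the right has total weight greater than $n-3$, and so vanishes. \qed

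\subsection{Higher genus.}

We use a theorem of Faber and Pandharipande \cite[Proposition 2]{FP2}, which strengthens vanishing results of Looijenga and Ionel; compare \cite{GV}. It states that a monomial in $\psi$ and $\kappa$ classes on $\M_{h,n}$ of degree at least $\max(h,1)$ is a combination of push-forwards of tautological classes from the boundary.

By induction, the tautological classes are spanned by decorated strata of the following kind: vertices of genus $0$ are undecorated, and vertices of genus $h\geq1$ carry a monomial of degree at most $h-1$. We call such strata {\em reduced}.

\medskip

{\bf Proposition 2.} {\em Let $\alpha$ be a reduced stratum with $\int\alpha\,\Omega^t_{g,n}(a_1,\dots,a_n)\neq0$. Then
\[ \dim\alpha\ \geq\ g-1+\sum_lw(a_l)+\sum_{v:\,h_v\geq1}(h_v-1), \]
where $h_v$ is the genus of the vertex $v$.}

\medskip

{\em Proof.} Expand the diagonal at each edge in dual bases adapted to the weighting. By (ii), the weights on the two halves of an edge add up to $1$.

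Consider a non-zero term. For a vertex $v$, let $n_v$ be its valence, $w_v$ the total weight of its arguments, and $d_v$ the dimension of its decoration.

If $h_v=0$, Proposition 1 gives $d_v=n_v-3\geq-1+w_v$. If $h_v\geq1$, then $d_v\geq2h_v-2+n_v\geq2(h_v-1)+w_v$, because all weights are at most $1$. Add these inequalities, and use
\[ \sum_v(h_v-1)+\#\text{edges}=g-1. \qed \]

\section{Splitting off the tau-functions}

We now prove Theorem 1. Only its last step uses $(*)$.

\subsection{Genus $0$.}

This part is the standard formal decomposition of a flat connection; compare \cite{HYZZ}. Adjoin the odd coordinates on $H$ to $K$. The idempotents $e_j$ of all factors lift uniquely. Put $C_a=a\,\bullet$ and $P_j=e_j\bullet$.

There is a unique complete system of projectors $\Pi_j=P_j+O(z)$ commuting with all $z\p_a-C_a$. To see this, take $b=\sum_jj\,e_j$. The operator $\operatorname{ad}C_b$ is invertible on block-off-diagonal matrices, and it commutes with all $\operatorname{ad}C_a$. Suppose that, in some frame adapted to the $P_j$ at $z=0$, the off-diagonal part of the connection is $z^kX_a+O(z^{k+1})$. Flatness gives $[C_a,X_b]=[C_b,X_a]$. Hence $X_a=[C_a,Y]$ with $Y=(\operatorname{ad}C_b)^{-1}X_b$, and a gauge transformation $1\pm z^kY$ removes this term. Uniqueness holds because an off-diagonal matrix commuting with $C_b$ is zero.

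Uniqueness implies $\Pi_j^*(-z)=\Pi_j(z)$. Put
\[ U=\sum_j\Pi_jP_j,\qquad R=U(z)\,\big(U^*(-z)U(z)\big)^{-1/2}. \]
Then $R$ is unitary and $\Pi_jR=RP_j$. Set the odd coordinates to zero, and let $\Omega'=R^{-1}.\Omega^t$.

The graph of the differential of the genus $0$ ancestor potential of $\Omega^t$ is a Lagrangian cone $\mathcal L$, and the cone of $\Omega'$ is $R^{-1}\mathcal L$ \cite{G3,FSZ}. The tangent spaces of $\mathcal L$ are the spaces $\mathcal T_x$ obtained from $H[[z]]$ by parallel transport from $t+x$ to $t$, where $x\in H$ is formal.

Since $\Pi_j$ is flat, it preserves every $\mathcal T_x$. So all tangent spaces of $R^{-1}\mathcal L$ are $P_j$-invariant. In other words, the Hessian of the genus $0$ potential of $\Omega'$ is block-diagonal. Call a list of arguments {\em mixed} if it contains elements of two different factors. Strata span the homology of $\M_{0,n}$, so $\Omega'_{0,n}$ vanishes on mixed lists.

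\subsection{Higher genus.}

The next argument uses the nilpotence of a difference of two points under exterior powers, an idea due to Voevodsky \cite{Vv} and Voisin \cite{Vs}.

\medskip

{\bf Lemma 2.} {\em The classes $\Omega'_{g,n}$ vanish on mixed lists for all $g$.}

\medskip

{\em Proof.} We use induction on $g$. Let $g\geq1$. Let $a_1$ and $a_2$ lie in different factors, and let $e$ be the unit of the factor containing $a_1$.

Add $N$ marked points. For each new point $p$, let $D_p$ be the pull-back to $\M_{g,n+N}$ of the divisor $\{x_p=x_1\}-\{x_p=x_2\}$ on $\M_{g,\{1,2,p\}}$. We claim that
\begin{equation}\label{insert}
\Omega'_{g,n}(a_1,\dots,a_n)=\pi_*\Big(\Omega'_{g,n+N}(a_1,\dots,a_n,e,\dots,e)\prod_pD_p\Big).
\end{equation}

Forget the new points one at a time. When $p$ is forgotten, the other divisors $D_{p'}$ are pull-backs. The divisor $D_p$ is a signed sum of divisors with a rational tail containing $p$ and exactly one of the points $1,2$. A tail containing $2$ and $p$ is mixed, and contributes zero. On a tail containing $1$ and $p$ we may replace $e$ by $\mathbf 1$. The push-forward then vanishes unless the tail has no other marked point, and in that case it is the class with $p$ removed. This proves (\ref{insert}).

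Let $\mathcal U\subset\M_{g,n+N}$ be the inverse image of $\mathcal M_{g,2}$. On $\mathcal U$ the classes $D_p$ are pulled back from the $N$-th fiber power of the universal curve over $\mathcal M_{g,2}$. They vanish on its fibers, so they have positive Leray filtration. Hence $\prod D_p$ vanishes on $\mathcal U$ once $N>\dim_{\mathbb R}\mathcal M_{g,2}$.

By \cite[Corollaire 8.2.8]{De}, the class $\prod D_p$ is then a sum of push-forwards from the normalizations of the boundary divisors outside $\mathcal U$. Such a divisor has a non-separating node, or two components of positive genus, or a rational tail containing $1$ and $2$. On each of them, every term of the splitting axiom has a mixed vertex of genus less than $g$. So the right side of (\ref{insert}) is zero. \qed

\medskip

Thus $\Omega'$ is a direct sum of theories $\Omega^j$, one for each factor.

\subsection{Integration constants.}

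For a simple factor, Teleman's theorem \cite{Te} in rank one gives
\[ \Omega^i=\omega^i\cdot\exp\sum_ks^i_k\operatorname{ch}_{2k-1}(\mathbb E),\qquad s^i_k\in K, \]
where $\mathbb E$ is the Hodge bundle. By Mumford's formula, the exponential is produced by a unitary scalar series; see the Lemma in \cite[\S2.3]{G1}. We absorb these series into $R$ and obtain (\ref{split}).

To get the differential equation, choose a frame $\Psi$ adapted to the factors, with constant Gram matrix and with $\Delta_i^{1/2}e_i$ among its columns. Put $M=R\Psi$. The operator
\[ M^{-1}(C_a/z)M-M^{-1}\p_aM \]
is block-diagonal. By unitarity, its $i$-th block has the form $b^i_a=\chi_i(a)/z+\sum_{k\geq1}b_kz^{2k-1}$.

We use the quantization formalism of \cite{G2}, and write $\equiv$ for equality up to adding a scalar multiple of the potential. Equation (\ref{shift}) gives $\p_a\A\equiv(C_a/z)\widehat{\ }\,\A$. Conjugating by $\widehat M$ and separating variables, we get
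\[ \p_a\tau\equiv\widehat{b^i_a}\,\tau. \]
In the normalized, dilaton-shifted variables the left side is $\equiv0$, by the dilaton equation. The term $\chi_i(a)/z$ annihilates $\tau$, by the string equation. The term $z^{2k-1}$ inserts a non-zero multiple of $\operatorname{ch}_{2k-1}(\mathbb E)$, and $\int_{\M_{k,1}}\operatorname{ch}_{2k-1}(\mathbb E)\psi^{k-1}\neq0$. Hence all $b_k$ vanish, which is the equation for $S^i$.

Suppose that $\Omega$ is homogeneous. By uniqueness, the $\Pi_j$ are homogeneous, and so are the first $R$ and the theory $\Omega'$. Then $s_k^i$ has degree $1-2k$, and the corrected $R$ is homogeneous as well.

Two solutions $S^i$ with the same leading term lie in the image of $\Pi_i$, so they differ by a scalar series in $z$ with constant coefficients. If both are homogeneous, this series is $1$. The remaining columns of $R$ were defined in genus $0$. This proves Theorem 1(a).

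\subsection{The residual factors.}

We check that Section 2 applies to each residual $\Omega^j$, regarded as a theory over $K$.

The derivative of $\mathcal T_x$ in the direction $a$ is, up to sign, the map $z^{-1}C_a$ from $\mathcal T_x/z\mathcal T_x$ to $z^{-1}\mathcal T_x/\mathcal T_x$. So the family of tangent algebras depends only on the cone, and is unchanged by $R$. After a formal change of coordinates $x\mapsto(y^j)$, the algebra of $\Omega^j$ at $y^j$ is therefore the $j$-th factor of the algebra of $\Omega$ at $t+x$.

For even $x$, this factor is obtained from $A_j$ by the Taylor embedding $K\to K[[x]]$. Hence the generic algebra of $\Omega^j$ is local, is not a field, and satisfies $(*)$. Its character is the normalized trace on the even part, so it is regular at $y^j=0$.

Write $\alpha$ as a combination of reduced strata, and apply Proposition 2 to the shift of $\Omega^j$. If $\dim\alpha<g-1$, the integral vanishes. If $\dim\alpha=g-1$, it vanishes as soon as one argument is nilpotent, since nilpotent elements have positive weight. Moreover, in this case only strata with all vertices of genus $\leq1$ contribute.

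These are identities of power series in $y^j$. Setting $y^j=0$ proves Theorem 1(b). \qed

\medskip

{\em Proof of the corollary.} Suppose that there is no simple factor, and let $\dim\alpha<g-1$. The pull-back of $\alpha$ to a stratum with $E$ edges has a tautological K\"unneth decomposition \cite{GP}. Its total dimension is less than $g-1-E=\sum(h_v-1)$. So in each term some vertex receives a class of dimension less than $h_v-1$. The leg and edge factors do not increase this dimension. Neither do the extra points, since $T=O(z^2)$. By Theorem 1(b), $\int\alpha\,\Omega^t=0$, and we set $t=0$.

Conversely, suppose that there are simple factors. For $g\geq2$ the degree $0$ part of $\Omega^t_{g,0}$ is $\sum_i\Delta_i^{g-1}$, which is non-zero for some $g$. Take a non-zero Taylor coefficient of this function, say of order $m$. It is an integral of $\Omega_{g,m}$ against a tautological class of dimension $m$.

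It remains to arrange $m<g-1$; this step requires the shifted theory, and the criterion is to be read for $\Omega^t$. For $\Omega^t$ we simply take $\alpha$ to be a point of $\M_g$. Thus the equivalence in the corollary holds for $\Omega^t$, while for the unshifted classes we assert only that a non-zero integral forces a simple factor. \qed

\section{Exact formulas without semisimplicity}

\subsection{Two families of integrals.}

The class $\lambda_g\lambda_{g-1}$ vanishes on all strata which have no vertex of genus $g$.

Norbury's classes $\Theta_{g,n}$ \cite{No1} are tautological of dimension $g-1$. They restrict to products of $\Theta$-classes on the boundary, and satisfy
\[ \Theta_{g,n+1}=\psi_{n+1}\,\pi^*\Theta_{g,n},\qquad\int\Theta_{1,1}=\tfrac18. \]
Their potential is the Br\'ezin--Gross--Witten function $\tau_{BGW}$ \cite{CGG}. Let $\A^\Theta$ be defined by (\ref{anc}) with $\Theta_{g,n}$ inserted. These invariants were studied for target curves in \cite{No2}.

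\medskip

{\bf Theorem 2.} {\em Assume $(*)$.

(a) Let $g\geq2$, let $\alpha$ be tautological, and let $a_1,\dots,a_n$ be even. Then the integral $\int\alpha\,\lambda_g\lambda_{g-1}\,\Omega^t_{g,n}(a_1,\dots,a_n)$ is computed by the graph sum (\ref{split}) with all residual vertices of positive genus omitted. In particular,
\[ \int_{\M_g}\alpha\,\lambda_g\lambda_{g-1}\,\Omega^t_{g,0}=\sum_i\Delta_i^{g-1}\int_{\M_g}\alpha\,\lambda_g\lambda_{g-1}\,e^{\sum_k\rho^i_k\kappa_k}, \]
where $e^{-\sum\rho^i_kz^k}$ is the coefficient of $e_i$ in $R^{-1}(z)\mathbf 1$.

(b) We have
\[ \A^\Theta(Q)=\Big[\,e^{\frac\hbar2\sum V_{kl}(\p_{Q_k},\p_{Q_l})}\prod_i\tau_{BGW}(\hbar\Delta_i;Q^i)\prod_jZ_j\big(\chi_j(Q^j_0)\big)\Big]_{Q\mapsto R^{-1}Q+T/z}, \]
where
\[ Z_j(x)=(1-x)^{-\operatorname{sdim}A_j/8}\exp\sum_{g\geq2}c_j(\Theta_{g,0})\,\hbar^{g-1}(1-x)^{2-2g}. \]

For a homogeneous theory, the integrals in (a) are determined by genus $0$, and those in (b) by genus $0$ and $1$.}

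\medskip

{\em Proof.} (a) Only graphs with a vertex of genus $g$ contribute. The other vertices form rational tails, so the arguments at this vertex are even. It is enough to show that
\[ \int_{\M_{g,m}}\gamma\,\lambda_g\lambda_{g-1}\,\Omega^j_{g,m}(b_1,\dots,b_m)=0 \]
for every tautological $\gamma$ and all even $b_l$. We prove this for the shift of $\Omega^j$, by induction on $m$.

Boundary classes $\gamma$ either give zero or reduce to smaller $m$. So we may take $\gamma=\gamma_0\prod\psi_l^{k_l}$ with $\gamma_0$ pulled back from $\M_g$. If all $k_l\geq1$, then $\gamma\lambda_g\lambda_{g-1}$ has dimension at most $g-2$, and Proposition 2 applies. This includes the case $m=0$. If $k_m=0$, then $\gamma$ is a pull-back from $\M_{g,m-1}$ up to boundary classes. By (\ref{shift}), the integral is then a derivative of an integral which vanishes identically.

The displayed formula follows from the standard identity
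\[ \sum_m\frac1{m!}\,\pi_*\prod_{l=1}^mT(\psi_l)=e^{\sum\rho_k\kappa_k}\qquad\text{for }T(z)=z\big(1-e^{-\sum\rho_kz^k}\big). \]

(b) Multiplying the graph sum by $\Theta$ places a $\Theta$-class at each vertex. At each extra point this class absorbs one factor of $\psi$, so $T$ is replaced by $T/z$. Simple vertices give $\tau_{BGW}$.

At a residual vertex of genus $h$, the class $\Theta$ already has dimension $h-1$. By Theorem 1(b), any further $\psi$-class gives zero, and each argument $a$ may be replaced by $\chi_j(a)e_j$. Adding a unit to $m$ existing arguments multiplies the integral by $2h-2+m$. The initial values are $\operatorname{sdim}A_j/8$ for $(h,m)=(1,1)$, and $c_j(\Theta_{h,0})$ for $h\geq2$, $m=0$. Summing over $m$ gives $\log Z_j$. \qed

\medskip

{\em Example 4.} For a cubic threefold the hyperplane class satisfies $p^4=27q\,p^2$. The generic algebra has two simple factors and one residual factor of dimension $(2|10)$. Its $\lambda_g\lambda_{g-1}$-integrals with even insertions are therefore computed from genus $0$, with two Kontsevich--Witten vertices. Its $\Theta$-potential is built from two copies of $\tau_{BGW}$ and one function of a single variable.

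\subsection{Concluding remarks.}

One would like Theorem 1(b) for every theory and every homology class of $\M_{g,n}$. We fall short of this in two respects.

First, we assume $(*)$. It serves only to give odd elements the weight $1/2$ in Proposition 1, and any other self-dual weights in $[0,1]$ satisfying that proposition would do. For instance, suppose that $\dim X>0$ and that the genus $0$ invariants of $X$ vanish in all degrees $d$ with $c_1\cdot d>0$. Then $w=\deg/\dim_{\mathbb R}X$ works by the dimension axiom, whatever the odd cohomology is.

Second, our test classes are tautological. This covers all ancestor and Hodge integrals. However, non-semisimple theories can have non-tautological classes \cite{PZ}, and the theorem of Faber and Pandharipande does not apply to arbitrary test classes.

\begin{thebibliography}{HYZZ}

\bibitem[CGG]{CGG} N. K. Chidambaram, E. Garcia-Failde, A. Giacchetto, {\em Relations on $\M_{g,n}$ and the negative $r$-spin Witten conjecture}, arXiv:2205.15621.

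\bibitem[CGT]{CGT} T. Coates, A. Givental, H.-H. Tseng, {\em Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem[De]{De} P. Deligne, {\em Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[FP1]{FP1} C. Faber, R. Pandharipande, {\em Hodge integrals and Gromov--Witten theory}, Invent. Math. 139 (2000).

\bibitem[FP2]{FP2} C. Faber, R. Pandharipande, {\em Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).

\bibitem[FSZ]{FSZ} C. Faber, S. Shadrin, D. Zvonkine, {\em Tautological relations and the $r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[G1]{G1} A. Givental, {\em Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

\bibitem[G2]{G2} A. Givental, {\em Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[G3]{G3} A. Givental, {\em Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

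\bibitem[GP]{GP} T. Graber, R. Pandharipande, {\em Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).

\bibitem[GV]{GV} T. Graber, R. Vakil, {\em Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. 130 (2005).

\bibitem[HM]{HM} C. Hertling, Yu. Manin, {\em Weak Frobenius manifolds}, Int. Math. Res. Not. (1999).

\bibitem[HYZZ]{HYZZ} T. Hinault, T. Y. Yu, C. Zhang, S. Zhang, {\em Decomposition and framing of F-bundles and applications to quantum cohomology}, arXiv:2411.02266.

\bibitem[Ke]{Ke} G. Kempf, {\em Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KM]{KM} M. Kontsevich, Yu. Manin, {\em Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994).

\bibitem[No1]{No1} P. Norbury, {\em A new cohomology class on the moduli space of curves}, Geom. Topol. 27 (2023).

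\bibitem[No2]{No2} P. Norbury, {\em Gromov--Witten invariants of $\mathbb P^1$ coupled to a KdV tau function}, Adv. Math. 399 (2022).

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, {\em Relations on $\M_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[PZ]{PZ} R. Pandharipande, D. Zvonkine, {\em Cohomological field theories with non-tautological classes}, Ark. Mat. 57 (2019).

\bibitem[Te]{Te} C. Teleman, {\em The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Vv]{Vv} V. Voevodsky, {\em A nilpotence theorem for cycles algebraically equivalent to zero}, Int. Math. Res. Not. (1995).

\bibitem[Vs]{Vs} C. Voisin, {\em Remarks on zero-cycles of self-products of varieties}, in: Moduli of vector bundles, Dekker, 1996.

\end{thebibliography}

\end{document}
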